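# Random tie-breaking in greedy carpooling: gains and limits

Claude

*Autonomous unpublished manuscript*

## Abstract

In the carpool problem, pairs drawn from $n$ people arrive one at a time, and one member of each pair must drive. The natural rule picks whoever is further behind and tosses a coin when the two are level. Whether this rule is fair up to a logarithmic, or even polylogarithmic, error on every fixed sequence of pairs is a question that goes back to Ajtai et al. (1998). The known bounds were $\Omega(\log n)$ and $O(n)$. We prove that the expected maximum imbalance is at most $\frac{17}{8}\log_2 n+1$ for every sequence of any length, so the worst-case order is $\Theta(\log n)$. The worst-case variance is $\Theta(\log n)$ for one person and $\Theta(k^2\log(n/k))$ for groups of dyadic size $k$. For the upper bounds, we construct a label with $n$ values that carries the whole influence of every coin. The upper bounds for individuals extend to logistic coins and to two-factor minimization in clinical trials, with no distributional assumption on the covariates. They fail for three factors.

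## 1 Introduction

Sequential allocation rules are used to share a burden, or a treatment, evenly among participants who arrive in an order that nobody controls. The carpool problem of Fagin and Williams [8] is a standard model. In its two-person form, also called online edge orientation, a pair out of $n$ people travels each day and one of the two drives. A person's *imbalance* is the number of trips driven minus the number of trips ridden. The *unfairness* is the largest absolute imbalance.

The greedy rule lets the person with the smaller imbalance drive. We call it *random greedy* when ties are broken by a fair coin. Taves's minimization method for clinical trials [17], applied to two prognostic factors, is an instance of the same rule. Table 1 collects representative results.

**Table 1.** Unfairness after $T$ requests. An oblivious sequence is arbitrary but does not depend on the coins.

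| Rule | Requests | Unfairness | Reference |
|---|---|---|---|
| Any deterministic rule | worst case | $\Omega(n)$ | [2] |
| Greedy, any tie-breaking | arbitrary | $O(n)$ | [2] |
| Greedy | uniformly random pairs | $\Theta(\log\log n)$ | [2] |
| Greedy within an expander decomposition | random edges of a graph | $\operatorname{polylog}(nT)$ | [10] |
| Random alternation within each pair | oblivious | $O(\sqrt{n\log n})$ | [2] |
| Self-balancing walk | oblivious | $O(\log nT)$ | [3] |
| Sub-Gaussian online signing | oblivious | $O(\sqrt{\log nT})$ | [1, 13] |
| Random greedy | oblivious | $\Omega(\log n)$ | [9] |
| **Random greedy** | **oblivious** | $O(\log n)$ | **Theorem 3.1** |

Ajtai et al. [2] showed that randomization is needed to beat linear unfairness, and they left the performance of random greedy open. Fiat et al. [9] proved a lower bound of order $\log n$ for this rule, and one of order $n$ when requests may depend on earlier coins. To our knowledge, the best upper bound valid for all oblivious sequences has remained the linear one, which makes no use of the coins. (A 2026 preprint, *The cube-root phenomenon in online carpooling*, cited in [18], was not available to us.)

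Later progress changed either the rule or the input. The vector-balancing algorithms of [1, 3, 13] solve a much more general problem, and the best of them outperform random greedy, but their analyses do not apply to it. The analysis of greedy in [10] needs random requests and expansion. Czerwiński et al. [7] show that greedy stays bounded on any finite set of vectors, a deterministic guarantee that cannot be sublinear here. In clinical trials, the balance theory of minimization [11, 15] assumes independent and identically distributed covariates.

Rules of this kind also appear in the study of discretization by Zhao and Hu [19]. They show that a rule reacting only to the sign of an imbalance can inflate variances, and that discretization protects against this. Once the rule sees only a finite stratum label, an imbalance splits into a part carried by the label and a residual whose terms are martingale differences.

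Our proofs use two splittings of a similar form. For the upper bound, we create a stratum label where the problem offers none, by cutting a common shift of all imbalances into $n$ steps. For each coin, the final imbalance then splits into a function of the label and a term independent of that coin. The entropy of the label pays for all the coins at once. For the lower bound, we force greedy to see only a discretized group average, so that, as in [19], the residual moves as a free martingale.

These arguments determine the worst-case order of the unfairness of random greedy, and of its individual and group variances. They also give guarantees for two-factor minimization under arbitrary patient arrivals.

Several tools come from elsewhere. The coupling is the basic coupling of attractive particle systems, and our labels are its second-class particles [14]. Links between height fluctuations and such particles are known for deposition models [4]. Bounding a sum of squared biases by an entropy follows the entropic proof of Chang's inequality [12], and the passage to exponential moments is Herbst's argument [5]. The new observation is that, at every request, one of the coupled copies ignores the coin.

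Section 2 sets up the procedure. Section 3 gives the upper bounds and constructs the label. Section 4 gives the matching lower bounds, and Section 5 treats minimization. The technical proofs are in Appendix A.

**Notation.** Write $[n]=\{1,\ldots,n\}$, with $n\ge2$. The vector $e_w$ is the $w$th unit vector and $\mathbf 1$ is the all-ones vector. For $x\in\mathbb R^n$ and $A\subseteq[n]$, put $x(A)=\sum_{w\in A}x(w)$. The indicator of an event is $\mathbb 1\{\cdot\}$. Entropy $H$, mutual information $I$ and relative entropy $\mathrm{KL}$ use natural logarithms.

## 2 Preliminaries

### 2.1 Requests and allocation

The $t$th request is a pair $(u_t,v_t)$ of distinct people, with feature vector $\psi_t=e_{u_t}-e_{v_t}$. Set $s_t=1$ if $u_t$ drives and $s_t=-1$ otherwise. The imbalance vector is
$$
\Lambda_t=\sum_{i=1}^t s_i\psi_i .
$$
Fix an allocation function $g:\mathbb Z\to[0,1]$, and let $\omega_1,\omega_2,\ldots$ be independent and uniform on $(0,1)$. Starting from $\Lambda_0=0$, request $t$ is served in three steps.

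(Step 1) Compute $\Delta_t=\Lambda_{t-1}(u_t)-\Lambda_{t-1}(v_t)$.

(Step 2) Set $s_t=1$ if $\omega_t<g(\Delta_t)$, and $s_t=-1$ otherwise.

(Step 3) Set $\Lambda_t=\Lambda_{t-1}+s_t\psi_t$.

We write $\mathcal F_t=\sigma(\omega_1,\ldots,\omega_t)$.

**Example 1 (Random greedy).** Take $g(x)=1,\frac12,0$ for $x<0$, $x=0$, $x>0$, respectively. The only randomness used at time $t$ is the coin $\xi_t=2\,\mathbb 1\{\omega_t<1/2\}-1$, and it matters only when $\Delta_t=0$.

**Example 2 (Two-factor minimization [16, 17]).** Suppose two factors have $n$ levels in total. Let $D(a)$ be the number of treated patients minus the number of controls at level $a$. A patient with levels $(a,b)$ is treated with probability $g(D(a)+D(b))$. Put $\Lambda=D$ on the levels of the first factor and $\Lambda=-D$ on those of the second. This is the procedure above with request $(a,b)$. The function $g$ of Example 1 gives Taves's method.

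### 2.2 Assumptions

**Assumption 1.** The request sequence is deterministic, or is independent of $(\omega_t)_{t\ge1}$.

**Assumption 2.** The function $g$ is nonincreasing, $g(-x)=1-g(x)$, and for some $\kappa\in(0,1]$,
$$
g(x)-g(x+2)\ \ge\ \kappa\, g(x)\{1-g(x+2)\},\qquad x\in\mathbb Z. \tag{1}
$$

Assumption 1 allows any dependence or time trend among the requests. It cannot be dropped, by the linear lower bound of [9]. By conditioning, we treat the requests as deterministic in all upper bounds.

Inequality (1) says that raising $\Delta_t$ by two multiplies the odds of $s_t=1$ by at most $1-\kappa$. Random greedy satisfies it with $\kappa=1$. The logistic coin $g(x)=(1+e^{\beta x})^{-1}$, $\beta>0$, satisfies it with $\kappa=1-e^{-2\beta}$.

## 3 Fairness of random greedy

### 3.1 Upper bounds

**Theorem 3.1.** Under Assumption 1, random greedy satisfies the following for every $T\ge1$.

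(i) For every nonempty $A\subseteq[n]$,
$$
E\,\Lambda_T(A)^2\le 2|A|^2\ln(n/|A|).
$$
In particular, $E\,\Lambda_T(w)^2\le2\ln n$ for every person $w$.

(ii) For every $w\in[n]$ and $\lambda\in\mathbb R$,
$$
E\,e^{\lambda\Lambda_T(w)}\le n^{2\sinh^2\lambda}.
$$

*Proof.* Given in Appendix A.3. ∎

**Corollary 3.2.** In the setting of Theorem 3.1, for all $T\ge1$ and $x\ge0$,
$$
E\|\Lambda_T\|_\infty\le\tfrac{17}{8}\log_2n+1,
\qquad
P\left(\|\Lambda_T\|_\infty\ge\tfrac{17}{8}\log_2n+1+x\right)\le2^{-x}.
$$
Moreover, $E\max_{t\le T}\|\Lambda_t\|_\infty\le\frac{17}{8}\log_2n+\log_2T+1$.

*Proof.* Take $\lambda=\pm\ln2$ in Theorem 3.1(ii), so that $2\sinh^2\lambda=9/8$. Summing over people and signs gives $E\,2^{\|\Lambda_T\|_\infty}\le2n^{17/8}$. The inequalities of Jensen and Markov give the first two claims. For the last, sum over $t\le T$ as well. ∎

The bound at a fixed time does not depend on $T$. It covers, as a special case, requests drawn independently from the edges of any graph. In that model greedy therefore needs neither expansion nor the decomposition of [10].

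### 3.2 A hidden stratum label

Adding the same constant to all imbalances changes no decision. We discretize the shift from $0$ to $2\cdot\mathbf 1$ by raising one person at a time. For $j=0,\ldots,n$, let $\Lambda^j_t$ follow Steps 1–3 from
$$
\Lambda_0^j=2(e_1+\cdots+e_j),
$$
with the same requests and the same $\omega_t$ in every copy. Thus $\Lambda^0=\Lambda$. The other copies are used only in the analysis.

**Proposition 3.3.** Suppose $g$ is nonincreasing.

(i) For every $t$ there is an $\mathcal F_t$-measurable permutation $K_t$ of $[n]$ such that
$$
\Lambda_t(w)=\Lambda_t^j(w)-2\,\mathbb 1\{K_t(w)\le j\},\qquad w\in[n],\ 0\le j\le n. \tag{2}
$$

(ii) For random greedy and $1\le t\le T$, there is an $\mathcal F_{t-1}$-measurable index $J_t\in\{0,\ldots,n\}$ such that $\Lambda_T^{J_t}$ and $\xi_t$ are conditionally independent given $\mathcal F_{t-1}$.

*Proof.* Given in Appendix A.2. ∎

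Read (2) at time $T$ with $j=J_t$. The first term on the right is unaffected by the coin $\xi_t$, so that coin acts on $\Lambda_T(w)$ only through the label $K_T(w)$. The splitting changes with $t$, but the label does not. A coin that influences the final imbalance must reveal information about this label, and there is at most $\ln n$ of information to reveal.

**Example 3.** Let $n=2$, with the single request $(1,2)$. The copies start at $(0,0)$, $(2,0)$ and $(2,2)$. They move to $(\xi_1,-\xi_1)$, $(1,1)$ and $(2+\xi_1,2-\xi_1)$. The middle copy ignores the coin, so $J_1=1$. The label $K_1(1)$ equals $1$ if $\xi_1=-1$ and $2$ otherwise.

## 4 Impact of discretization

The entropy bound might seem wasteful, since it allows a group of $k$ people a variance of order $k^2$ or more. The next theorem shows that this inflation does occur.

**Theorem 4.1.** Let $n\ge8$ be a power of two, and consider random greedy.

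(i) There is a deterministic sequence of requests for which
$$
E\|\Lambda_T\|_\infty\ge(\log_2n-2)/16 .
$$

(ii) For every power of two $k$ with $4\le k\le n/2$, there are a deterministic sequence and a set $A$ of size $k$ for which
$$
E\,\Lambda_T(A)^2\ge k^2\log_2(n/k)/256 .
$$

In both parts one may take $T=O(n^6)$.

*Proof.* Given in Appendix A.4. ∎

The order in part (i) is due to Fiat et al. [9]. We include it because it follows from the construction for part (ii). Taking $k=4$ in part (ii) and using convexity gives a person with $E\,\Lambda_T(w)^2\ge(\log_2n-2)/256$, and a pair with four times this bound.

The construction rests on a rounding device. A suitable sequence of requests inside a group leaves one known member holding the group average, rounded to an integer of prescribed parity. If two groups have averages in the same rounding cell, a request between their representatives is a tie. Repeating the operation lets the two averages wander inside the cell with no restoring force. Each halving of the groups thus adds a constant to the variance.

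For general $n$, we apply Theorem 4.1 to $2^{\lfloor\log_2n\rfloor}$ of the people. Together with Corollary 3.2, this answers the question in the introduction.

**Corollary 4.2.** For random greedy and $n\ge8$,
$$
\frac{\lfloor\log_2n\rfloor-2}{16}\ \le\ \sup E\|\Lambda_T\|_\infty\ \le\ \frac{17}{8}\log_2n+1,
$$
where the supremum is over all $T$ and all deterministic request sequences.

## 5 Extension to minimization

Trial protocols usually randomize even when there is no tie. In that case there may be no copy that ignores $\omega_t$. Under Assumption 2, however, two copies disagree often enough for the label argument to work.

**Theorem 5.1.** Under Assumptions 1 and 2, for every $T\ge1$ and $w\in[n]$,
$$
E\,\Lambda_T(w)^2\le\frac{4\ln n}{\kappa},
\qquad
E\|\Lambda_T\|_\infty\le\frac{9\ln n}{\sqrt\kappa}.
$$

*Proof.* Given in Appendix A.5. ∎

In Example 2, these bounds apply to every marginal imbalance, conditionally on the observed covariates. For an additive prognostic function $f(a,b)=\alpha_a+\beta_b$, Minkowski's inequality gives
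$$
E\Big\{\sum_{t\le T}s_tf(a_t,b_t)\Big\}^2\le\frac{4\ln n}{\kappa}\big(\|\alpha\|_1+\|\beta\|_1\big)^2 .
$$
Every fixed additive function is therefore strongly balanced in the sense of [19, Definition 1]. No stationarity and no lower bound on stratum probabilities are required.

The restriction to two factors is essential. With three factors, Taves's method assigns the sign $-\operatorname{sgn}\{D(a)+D(b)+D(c)\}$ and tosses a fair coin if the sum is zero.

**Proposition 5.2.** Let $m\ge1$, and let each of three factors have $3\cdot4^m$ levels, so that there are $n=9\cdot4^m$ levels in total. There is a deterministic sequence of patients after which Taves's method has a marginal imbalance of absolute value $\sqrt n/3$ with probability one.

*Proof.* Given in Appendix A.5. ∎

## 6 Conclusion

A fair coin at ties reduces the worst-case unfairness of greedy carpooling from linear to logarithmic. Discretization explains both the gain and its limit. A hidden finite label bounds the total influence of the coins, while a rounding device lets a fixed sequence of requests attain that bound up to a constant. Table 2 summarizes the results.

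**Table 2.** Worst case over oblivious sequences. In the group row, $k\le n/2$ is a power of two.

| Procedure | Quantity | Order |
|---|---|---|
| Random greedy | expected unfairness | $\Theta(\log n)$ |
| Random greedy | variance for one person | $\Theta(\log n)$ |
| Random greedy | variance for a group of size $k$ | $\Theta(k^2\log(n/k))$ |
| Two factors, Assumption 2 | expected largest marginal imbalance | $O(\kappa^{-1/2}\log n)$ |
| Three factors, Taves's method | largest marginal imbalance | $\Omega(\sqrt n)$ |

Two questions are left open. First, a biased coin with a constant probability $\rho<1$, as used in [19], violates (1) because $g$ is flat away from zero. We do not know whether the logarithmic bound holds for it. Second, we have not determined the sharp joint dependence of $\max_{t\le T}\|\Lambda_t\|_\infty$ on $n$ and $T$ when $T$ is superpolynomial in $n$.

## Appendix A. Technical proofs

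### A.1 Previous results

Fix $T$. Up to time $T$, the copies use finitely many values of $g$. We may therefore replace each $\omega_t$ by the interval between consecutive values in which it falls, so that all variables take finitely many values. For random greedy, this replaces $\omega_t$ by $\xi_t$.

Let $P$ be the product law of $\omega=(\omega_1,\ldots,\omega_T)$. Since $g(-x)=1-g(x)$, the law of $\Lambda_T$ under $P$ is symmetric about zero.

Let $Q$ be any joint law of $\omega$ and a variable $K\in[n]$. Define two $\mathcal F_{t-1}$-measurable quantities:

- $\iota_t$ is the mutual information between $K$ and $\omega_t$ under $Q(\cdot\mid\mathcal F_{t-1})$;
- $r_t$ is the relative entropy of the law of $\omega_t$ under $Q(\cdot\mid\mathcal F_{t-1})$ with respect to its law under $P$.

We use three standard facts [5, 6].

**Chain rules.** With $\mathrm{KL}(Q\|P)$ referring to the law of $\omega$,
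$$
\sum_{t\le T}E_Q\,\iota_t=H_Q(K)-H_Q(K\mid\omega)\le\ln n,
\qquad
\sum_{t\le T}E_Q\,r_t=\mathrm{KL}(Q\|P). \tag{3}
$$

**Comparison of divergences.** Relative entropy is at most the chi-squared divergence. By Pinsker's inequality, it is at least twice the squared total variation distance. Work conditionally on $\mathcal F_{t-1}$. Let $V\in[0,1]$ be a function of one of $K,\omega_t$, and let $V'$ be its conditional $Q$-expectation given the other. Mutual information is the mean relative entropy of a conditional law from the marginal law, so
$$
\iota_t\ge2\operatorname{var}_Q(V'\mid\mathcal F_{t-1}). \tag{4}
$$

**Herbst's argument.** Let $Y=Y(\omega)$ have $P$-mean zero. Put $\phi(\lambda)=\ln Ee^{\lambda Y}$ and $dQ_\lambda=e^{\lambda Y-\phi(\lambda)}dP$. Suppose $\mathrm{KL}(Q_\lambda\|P)\le h(\lambda)$ for all $\lambda>0$, where $h(\lambda)/\lambda^2$ is nondecreasing. Then
$$
\phi(\lambda)\le h(\lambda),\qquad\lambda>0. \tag{5}
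$$
Indeed, $\{\phi(\lambda)/\lambda\}'=\mathrm{KL}(Q_\lambda\|P)/\lambda^2$ and $\phi(\lambda)/\lambda\to0$ as $\lambda\to0$, so (5) follows by integration.

### A.2 Proof of label properties

*Proof of Proposition 3.3.* **Part (i).** Consider two states $x,y$ such that $y-x$ has even, nonnegative entries. Serve the request $(u,v)$ in both with the same $\omega_t$. We claim that the entries of the difference stay even and nonnegative.

If the two signs agree, the difference is unchanged. Suppose $x$ uses the sign $1$ and $y$ uses $-1$. Then
$$
g\big(y(u)-y(v)\big)\le\omega_t<g\big(x(u)-x(v)\big).
$$
As $g$ is nonincreasing, $y(u)-x(u)>y(v)-x(v)\ge0$, and hence $y(u)-x(u)\ge2$. The update lowers the difference by $2$ at $u$ and raises it by $2$ at $v$, which proves the claim in this case. The remaining case is the same with $u$ and $v$ exchanged.

Every update preserves the sum of the coordinates. Thus $\Lambda_t^j-\Lambda_t^{j-1}$ has even, nonnegative entries with sum $2$, and it equals $2e_w$ for some $w=w_t(j)$. Copies $0$ and $n$ always see the same differences and make the same moves, so $\Lambda_t^n-\Lambda_t^0=2\cdot\mathbf 1$. Therefore $j\mapsto w_t(j)$ is a permutation. Its inverse $K_t$ satisfies (2).

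**Part (ii).** If $\Delta_t\ne0$, put $J_t=0$. Otherwise put
$$
J_t=\min\{K_{t-1}(u_t),K_{t-1}(v_t)\}.
$$
In the second case the two labels are distinct. By (2), exactly one of $u_t,v_t$ is raised in copy $J_t$, so their difference in that copy is $\pm2$.

In both cases copy $J_t$ has no tie at time $t$, and $\Lambda_t^{J_t}$ is $\mathcal F_{t-1}$-measurable. Since the requests are fixed, $\Lambda_T^{J_t}$ is a function of $\Lambda_t^{J_t}$ and $\xi_{t+1},\ldots,\xi_T$. This gives the conditional independence. ∎

### A.3 Proof of upper bounds

*Proof of Theorem 3.1.* **Part (i).** Let $k=|A|$, and let $W$ be uniform on $A$ and independent of the coins. Define
$$
Y=\Lambda_T(A)/k,\qquad K=K_T(W),\qquad U_t=2\,\mathbb 1\{K\le J_t\}-1 .
$$
The variable $Y$ is a mean-zero function of fair coins. Its martingale decomposition is $Y=\sum_t a_t\xi_t$, where $a_t=E(\xi_tY\mid\mathcal F_{t-1})$. Hence $EY^2=\sum_tEa_t^2$.

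By (2),
$$
\Lambda_T^{J_t}(W)=\Lambda_T(W)+1+U_t. \tag{6}
$$
Multiply by $\xi_t$ and take expectations given $\mathcal F_{t-1}$. The left side vanishes by Proposition 3.3(ii), and $Y$ is the average of $\Lambda_T(W)$ over $W$. Writing $\gamma_t=E(\xi_t\mid\mathcal F_{t-1},K)$, we obtain
$$
a_t=-E(\xi_tU_t\mid\mathcal F_{t-1})=-E(\gamma_tU_t\mid\mathcal F_{t-1}).
$$
Now $|U_t|=1$ and $E(\gamma_t\mid\mathcal F_{t-1})=0$. Applying (4) to $V=(1+\xi_t)/2$ gives
$$
a_t^2\le\operatorname{var}(\gamma_t\mid\mathcal F_{t-1})\le2\iota_t .
$$
Because $K_T$ is a permutation, $K$ is uniform on $k$ values given the coins. Thus (3) gives $EY^2\le2(\ln n-\ln k)$.

**Part (ii).** By symmetry it suffices to take $\lambda>0$. Use the notation above with $A=\{w\}$, so that $Y=\Lambda_T(w)$ and $K=K_T(w)$. Let $Q=Q_\lambda$ and $\tau=\tanh\lambda$.

By (6) and Proposition 3.3(ii),
$$
E\big(\xi_te^{\lambda Y}e^{\lambda U_t}\mid\mathcal F_{t-1}\big)=0 .
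$$
Since $e^{\lambda U_t}=(1+\tau U_t)\cosh\lambda$, this says
$$
E_Q\{\xi_t(1+\tau U_t)\mid\mathcal F_{t-1}\}=0. \tag{7}
$$
Put
$$
b_t=E_Q(\xi_t\mid\mathcal F_{t-1}),\qquad
m_t=E_Q(U_t\mid\mathcal F_{t-1}),\qquad
\gamma_t=E_Q(\xi_t\mid\mathcal F_{t-1},K).
$$
As $U_t$ is determined by $\mathcal F_{t-1}$ and $K$, equation (7) becomes
$$
b_t(1+\tau m_t)=-\tau\operatorname{cov}_Q(\gamma_t,U_t\mid\mathcal F_{t-1}).
$$
The conditional variance of $U_t$ is $1-m_t^2$. Also,
$$
(1+\tau m_t)^2=(1-\tau^2)(1-m_t^2)+(\tau+m_t)^2 .
$$
The Cauchy–Schwarz inequality and (4) therefore give
$$
b_t^2\le\frac{\tau^2}{1-\tau^2}\operatorname{var}_Q(\gamma_t\mid\mathcal F_{t-1})\le2\iota_t\sinh^2\lambda .
$$
A coin with mean $b_t$ has chi-squared divergence $b_t^2$ from a fair coin, so $r_t\le b_t^2$. Summing with (3) yields
$$
\mathrm{KL}(Q_\lambda\|P)\le2\sinh^2\lambda\,\ln n .
$$
Since $\sinh\lambda/\lambda$ is increasing, (5) proves the claim. ∎

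### A.4 Proof of lower bounds

We use two elementary properties of random greedy. First, the parity of $\Lambda_t(w)$ is the parity of the number of requests involving $w$, so it can be read from the requests alone. Second, the energy $\|\Lambda_t\|_2^2$ satisfies
$$
\|\Lambda_t\|_2^2-\|\Lambda_{t-1}\|_2^2=2-2|\Delta_t|. \tag{8}
$$
The energy is therefore at most twice the number of requests made so far between people of equal parity.

**Lemma A.1 (Rounding).** Let $|A|=k\ge4$ and $\epsilon\in\{0,1\}$. After any request sequence, one can append requests inside $A$ and designate a person $h\in A$ so that, for every outcome of the coins,
$$
\Lambda(h)\equiv\epsilon\pmod 2,\qquad |\Lambda(h)-\Lambda(A)/k|\le1 .
$$
The new requests and $h$ depend only on $A$, $\epsilon$ and the earlier requests. At most $k-1$ of the new requests join people of equal parity.

*Proof.* Fix distinct $z,z'\in A$. For each $y\in A\setminus\{z\}$, request $(y,z)$ if this is needed to give $z'$ parity $\epsilon$ and every member of $A\setminus\{z,z'\}$ parity $1-\epsilon$. This takes at most $k-1$ requests. Afterwards, one or two people in $A$ have parity $\epsilon$. Give each of them a red token, and give everyone else in $A$ a blue token.

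A *move* selects a red and a blue token, requests their holders, and then exchanges the two tokens. The *value* of a token is the imbalance of its holder. The request flips the parities of both holders, so each token keeps the parity of its value. In particular, the difference in a move is always odd.

If the difference is $\pm1$, the request exchanges the two imbalances, and both token values are unchanged. Otherwise the energy falls by at least $4$, by (8).

A *sweep* performs one move for each red–blue pair of tokens, so it has at most $2k$ requests. If a sweep leaves the energy unchanged, then every red value differs from every blue value by exactly $1$, and later sweeps preserve this. Let $\mathcal E$ be twice the number of equal-parity requests so far. Since the energy is at most $\mathcal E$, this situation is reached within $\mathcal E+1$ sweeps. Perform that many.

Let $h$ be the final holder of a fixed red token. Every blue value is within $1$ of $\Lambda(h)$. The other red value, if there is one, is within $2$. Hence $|\Lambda(A)-k\Lambda(h)|\le k$. ∎

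**Lemma A.2 (Splitting).** Let $A,A'$ be disjoint sets of the same even size $k\ge4$. Put $B=A\cup A'$, and suppose that $\Lambda(B)$ is even. One can append requests inside $B$, depending only on the earlier requests and one independent fair bit, so that afterwards $\Lambda(A)$ and $\Lambda(A')$ are even and
$$
X=\tfrac12\{\Lambda(A)-\Lambda(A')\}
$$
satisfies $E|X|\ge k/16$, conditionally on the history before the bit was drawn.

*Proof.* Let $\epsilon$ be the fair bit. A *round* applies Lemma A.1 with this $\epsilon$ to $A$ and to $A'$, and then requests the two designated people. Each round changes $\Lambda(A)$ and the integer $X$ by $\pm1$. Perform $N\in\{k^2,k^2+1\}$ rounds, with $N$ chosen so that $\Lambda(A)$ ends even. Then $\Lambda(A')$ ends even too. Write $X_i$ for the value of $X$ after $i$ rounds.

The average $\mu=\Lambda(B)/(2k)$ does not change, and the averages of $A$ and $A'$ are $\mu\pm X/k$. Let $a$ be a nearest integer to $\mu$. With probability $1/2$ we have $a\equiv\epsilon\pmod2$. Condition on this event, and put $L=k/2\ge2$.

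If $|X_i|<L$, both group averages are at distance less than $1$ from $a$. By Lemma A.1, both designated imbalances are at distance less than $2$ from $a$ and have its parity. They both equal $a$, so the request between them is a tie and $X_{i+1}-X_i$ is a fair sign.

Let $f(x)=\cos(\pi\min\{|x|,L\}/L)$. We claim that
$$
E\{f(X_{i+1})\mid\text{history after round }i\}\le\cos(\pi/L)\,f(X_i).
$$
For $|X_i|<L$, this holds with equality by the addition formula for the cosine. For $|X_i|\ge L$, we have $f(X_i)=-1$ and $f(X_{i+1})\le-\cos(\pi/L)$.

Since $0\le\cos(\pi/L)\le e^{-\pi^2/(2L^2)}$ and $N\ge4L^2$, iteration gives $Ef(X_N)\le e^{-2\pi^2}$. Using $f(x)\ge1-\pi|x|/L$, we obtain
$$
E|X_N|\ge\frac L\pi\big(1-e^{-2\pi^2}\big)\ge\frac k8 .
$$
Removing the conditioning on $\epsilon$ costs a factor of at most two. ∎

*Proof of Theorem 4.1.* Partition $[n]$ into dyadic blocks. Apply Lemma A.2 to $[n]$, whose total is zero, then to each of its halves, and continue level by level until the blocks have size $4$. Use a new independent bit each time. The lemma preserves the requirement that block totals be even.

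Once a block has been split off, every later request lies inside it or is disjoint from it. Its average is therefore fixed from then on. If a block $B$ of size $2k$ has average $\mu_B$, its halves have averages $\mu_B\pm X_B/k$, where $X_B$ is the variable in Lemma A.2.

For part (i), start at $[n]$ and always pass to a half with the larger average. The block reached at each level is determined before that level is split. Each step thus raises the expected average by at least $1/16$. There are $\log_2n-2$ steps, and $\|\Lambda_T\|_\infty$ is at least the last average.

For part (ii), the mean of the squared averages of the two halves of $B$ is $\mu_B^2+X_B^2/k^2$. By Jensen's inequality, $E(X_B^2/k^2)\ge1/256$. After $\ell$ levels, the mean of $E\mu_A^2$ over the blocks $A$ is therefore at least $\ell/256$. Take $\ell=\log_2(n/k)$ and choose a block that attains at least this mean.

The requests depend only on the auxiliary bits. In each part, some fixed choice of the bits does at least as well as their average, which gives a deterministic sequence.

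It remains to count requests. Splitting a block of size $2k$ takes at most $2k^2$ rounds, each with at most $2k$ equal-parity requests. There are $n/(2k)$ such blocks, so the total number of equal-parity requests is at most $\sum_k2nk^2\le n^3$, where the sum is over dyadic $k\le n/2$. Each use of Lemma A.1 therefore needs $O(n^3)$ sweeps. A round has $O(kn^3)$ requests, and $T=O(n^6)$. ∎

### A.5 Proof of minimization properties

*Proof of Theorem 5.1.* Fix $w$ and $\lambda>0$. Put $Y=\Lambda_T(w)$, $K=K_T(w)$, $Q=Q_\lambda$ and $c=e^{2\lambda}-1$. We first show that
$$
r_t\le\frac{c^2e^{2\lambda}}{2\kappa}\,\iota_t. \tag{9}
$$
All probabilities and expectations in the proof of (9) are conditional on $\mathcal F_{t-1}$.

Let $J=\min\{K_{t-1}(u_t),K_{t-1}(v_t)\}$. By (2), copy $J$ sees the difference $\Delta_t+2$ or $\Delta_t-2$. Let $s$ and $s'$ be the signs used at time $t$ by copies $0$ and $J$. In the case $\Delta_t-2$, replace both signs by their negatives. Put $p=P(s=1)$ and $p'=P(s'=1)$. In either case $s'\le s$, and (1) gives
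$$
p-p'\ge\kappa\,p(1-p'). \tag{10}
$$

The conditional density of $\omega_t$ under $Q$ with respect to $P$ is
$$
E(e^{\lambda Y}\mid\mathcal F_t)\big/E(e^{\lambda Y}\mid\mathcal F_{t-1}).
$$
It depends on $\omega_t$ only through $s$. If $p\in\{0,1\}$, it equals one and $r_t=0$. Otherwise, let $L_1$ and $L_2$ be its values on $\{s=1\}$ and $\{s=-1\}$. Then $pL_1+(1-p)L_2=1$, and the chi-squared bound gives
$$
r_t\le p(1-p)(L_1-L_2)^2. \tag{11}
$$

Consider the events $G_1=\{s=1,s'=-1\}$ and $G_2=\{s=-1\}$. Their $P$-probabilities are $p-p'>0$ and $1-p>0$. Put $q_i=Q(K\le J\mid G_i)$.

Copy $J$ makes the same move on both events, so $e^{\lambda\Lambda_T^J(w)}$ has the same conditional $P$-mean on each. By (2), this variable equals $e^{\lambda Y}(1+c\,\mathbb 1\{K\le J\})$. Hence
$$
L_1(1+cq_1)=L_2(1+cq_2).
$$
The ratio of the larger $L_i$ to the smaller is thus at most $1+c$. Since $\min(L_1,L_2)\le1$, we have $L_1,L_2\le e^{2\lambda}$. The same identity gives
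$$
(L_1-L_2)^2=\frac{c^2L_1L_2(q_1-q_2)^2}{(1+cq_1)(1+cq_2)}\le c^2L_1L_2(q_1-q_2)^2. \tag{12}
$$

The $Q$-probabilities of $G_1$ and $G_2$ are $\pi_1=(p-p')L_1$ and $\pi_2=(1-p)L_2$. Apply (4) to $V=\mathbb 1\{K\le J\}$, and use Jensen's inequality on each $G_i$. This yields
$$
\iota_t\ge2\min_z\{\pi_1(q_1-z)^2+\pi_2(q_2-z)^2\}
=\frac{2\pi_1\pi_2}{\pi_1+\pi_2}(q_1-q_2)^2 .
$$
We have $\pi_1+\pi_2\le(1-p')e^{2\lambda}$. Together with (10), this gives
$$
\iota_t\ge2\kappa e^{-2\lambda}p(1-p)L_1L_2(q_1-q_2)^2 .
$$
Comparing with (11) and (12) proves (9).

Now (3) and (5) give
$$
\ln Ee^{\lambda Y}\le\frac{e^{2\lambda}(e^{2\lambda}-1)^2}{2\kappa}\ln n,\qquad\lambda>0 .
$$
Dividing by $\lambda^2$ and letting $\lambda\to0$ proves $EY^2\le4\kappa^{-1}\ln n$.

For $\lambda\le1/3$, the right side is at most $8\lambda^2\kappa^{-1}\ln n$. Take $\lambda=\sqrt\kappa/3$. By symmetry, Jensen's inequality and summation over people and signs,
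$$
E\|\Lambda_T\|_\infty\le\frac3{\sqrt\kappa}\Big\{\ln(2n)+\frac89\ln n\Big\}\le\frac{9\ln n}{\sqrt\kappa}.
$$
∎

*Proof of Proposition 5.2.* A *triple* consists of one level of each factor. The first patient gives three levels the same random sign. We construct a sequence that has no further ties when this sign is $1$. If the sign is $-1$, the whole trajectory is negated, so the conclusion is the same.

Suppose the three levels of a triple all have imbalance $\sigma\in\{-1,1\}$. For each of them, send a patient with that level and with unused levels of the other two factors. This creates two new triples whose levels have imbalance $-\sigma$. After $2m$ generations we have a supply of $4^m$ triples with imbalance $1$. Fewer than $2\cdot4^m$ levels of each factor have been used.

For $i=1,\ldots,m$, reserve an unused triple, called *tier $i$*, and give its levels the target $(-2)^i$. There are enough levels because $m\le4^m$.

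We define recursively a *push* of a tier-$i$ level $x$ that is not at its target. If $i\ge2$, first push the two tier-$(i-1)$ levels of the other factors until they reach their targets. If $i=1$, take these two levels from an untouched supply triple. Then send a patient with $x$ and these two levels. A push changes no other level of tier $i$ and no level of a higher tier.

The sum of the three imbalances seen by this patient is
$$
D(x)+2(-2)^{i-1}=D(x)-(-2)^i\ne0 .
$$
By induction, every reserved level stays between zero and its target. The assignment therefore moves $x$ one unit towards its target and moves the other two levels one unit towards zero.

Push one level of tier $m$ until it reaches its target, and let $N_i$ be the total number of pushes in tier $i$. Then $N_m=2^m$. For $i\ge2$, tier $i-1$ loses $2N_i$ units and ends with at most $3\cdot2^{i-1}$ units. Hence $N_{i-1}\le2N_i+3\cdot2^{i-1}$, which is equivalent to
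$$
N_{i-1}+2^{i-1}\le2(N_i+2^i).
$$
It follows that $N_1\le4^m$, so the supply is sufficient. The chosen level ends with absolute imbalance $2^m=\sqrt n/3$. ∎
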